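\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title[Height fluctuations in the Bragg glass model]{Log-concavity and height
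fluctuations in the Bragg glass model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a three-dimensional elastic manifold in a periodic Gaussian
potential, the standard model of the Bragg glass, has roughness exponent zero.
In a box of side $L$ with zero boundary values, its maximal height is at most of
order $(\log L)^{5/2}$, at every temperature and every disorder strength. The
previous bound on the height was $L^{1/4}$. On the torus, the mean-square
displacement at distance $r$ is at most of order $(\log r)^3$, and for
long-range elasticity the upper bound has the predicted order $\log r$. We also
lower the bound on the two-dimensional exponent from $1/2$ to $1/3$, and prove
polylogarithmic delocalization for short-range potentials in the critical
dimension four.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

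\section{Introduction}\label{sec:intro}
An elastic manifold is a displacement field that balances an elastic energy
against a quenched random potential. The model was introduced for the flux-line
lattice of a superconductor with impurities \cite{Larkin}, and it also describes
pinned charge density waves \cite{FukuyamaLee}. In both examples, translating
the medium by one lattice spacing reproduces the same configuration, so the
random potential is a periodic function of the displacement. The basic question
is how quickly the displacement grows with distance. We answer it at the level
of exponents in the physical dimension three.

Larkin \cite{Larkin} replaced the potential by a random force and found a
mean-square displacement of order $r^{4-d}$ at distance $r$ in dimension $d<4$.
This approximation fails beyond the Larkin length, where the displacement
becomes comparable to the period. Villain and Fernandez \cite{VillainFernandez},
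Nattermann \cite{Nattermann}, Korshunov \cite{Korshunov}, and Giamarchi and Le
Doussal \cite{GiamarchiLeDoussal} predicted that in dimension three the growth
then slows down to order $\log r$. The resulting phase is called the Bragg
glass. It is supported by simulations \cite{McNamara} and by neutron diffraction
experiments \cite{Klein}. In dimension two, the prediction at low temperature is
$(\log r)^2$ \cite{CardyOstlund,TonerDiVincenzo}. For potentials with
short-range correlations, the functional renormalization group predicts
power-law roughness below dimension four and a power of the logarithm in
dimension four \cite{Fisher}.

Rigorous work has mostly concerned the destruction of order. Aizenman and Wehr
\cite{AizenmanWehr} showed that a random field destroys the magnetization of
systems with a continuous symmetry in dimensions $d\le4$, and Dario, Harel, and
Peled \cite{DHP} made this quantitative. Garban and Sep\'ulveda \cite{GS} proved
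logarithmic lower bounds for the two-dimensional random-phase sine-Gordon model.
Ben Arous, Bourgade, and McKenna \cite{BBM} and Ben Arous and Kivimae \cite{BK}
analyzed elastic manifolds in the limit of infinitely many components.

The closest earlier work is that of Dembin, Elboim, Hadas, and Peled
\cite{DEHP}. For ground states in a box of side $L$, they bound the expected
height by order $L^{(4-d)/4}$ when $d\le3$, and by order $\log L$ when $d=4$.
These bounds cover both periodic and short-range potentials, and to our
knowledge they are the best available for either class. In particular, no
subpolynomial bound was known for the three-dimensional periodic model. For
short-range Gaussian potentials with $n$ components in dimension four, they also
prove a lower bound of order $(\log\log L)^{1/(n+4)}$.

Our starting point comes from spin glasses. In their work on the
Sherrington--Kirkpatrick model, Aronow and Lopatto
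\cite[Sections~2 and~5]{AronowLopatto} use gauge symmetry to pin a sampled spin
configuration. They observe that the disorder then has a log-concave law, and
they apply the inequalities of Pr\'ekopa and Brascamp--Lieb to it. We transfer
this argument to elastic manifolds. The role of gauge transformations is played
by site-dependent shifts of the height, known in physics as the statistical tilt
symmetry \cite{SVBO}. These shifts do not preserve the elastic energy. However,
the error is affine in the pinned configuration, and we obtain joint
log-concavity in the disorder and the configuration. It follows that the
disorder-averaged law of the manifold is log-concave and that Larkin's
approximation is an upper bound for its covariance.

The other ingredient is an inequality that uses periodicity to replace a large,
slowly varying shift by its rounding error modulo the period. It bounds the
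variance at one scale in terms of the variances at smaller scales. Log-concavity
then converts these variance bounds into bounds on the whole manifold.

\subsection{Main results}
Fix $d\ge2$ and $n\ge1$. Let $R:\R^n\to\R$ be smooth, nonconstant, and positive
definite. Let $(V_x)$ be independent centered Gaussian fields on $\R^n$, indexed
by lattice sites, with
\[
 \E V_x(u)V_x(v)=R(u-v).
\]
We call the potential \emph{periodic} if $R$ is $2\pi\Z^n$-periodic, and
\emph{short-range} if $R$ has compact support and $\int R>0$. The basic periodic
example is $V_x(u)=\lambda(g_x\cos u+g_x'\sin u)$, with independent standard
Gaussian coefficients. Let $\kappa>0$ be the largest eigenvalue of
$-\nabla^2R(0)$. It measures the strength of the disorder.

A configuration assigns a height $\phi_x\in\R^n$ to each site. Write
$(\phi,\psi)=\sum_x\phi_x\cdot\psi_x$ and $\|\phi\|^2=(\phi,\phi)$. The
Hamiltonian is
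\begin{equation}\label{eq:model}
 H(\phi)=\cE(\phi)-\sum_xV_x(\phi_x),\qquad \cE(\phi)=\frac12(\phi,A\phi).
\end{equation}
Let $\Delta$ be the lattice Laplacian, normalized so that $(\phi,-\Delta\phi)$
is the sum of $|\phi_x-\phi_y|^2$ over nearest-neighbor edges. We consider two
settings.
\begin{itemize}[leftmargin=2em]
\item In the \emph{box} $\Lambda_L=\{x\in\Z^d:|x|_\infty\le L\}$, we set
$\phi=0$ outside $\Lambda_L$ and take $A=-\Delta$.
\item On the \emph{torus} $\T_L=(\Z/L\Z)^d$, with $L\ge3$, we assume that the
potential is periodic and take $A=(-\Delta)^{\alpha/2}$ with $0<\alpha\le2$.
Configurations that differ by a constant in $2\pi\Z^n$ are identified. The
nearest-neighbor model is $\alpha=2$.
\end{itemize}

For $0<\beta<\infty$, the Gibbs measure has density proportional to
$e^{-\beta H}$, and $\langle\cdot\rangle$ denotes its expectation. For
$\beta=\infty$ we take $\phi$ to be a minimizer of $H$. It is almost surely
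unique, up to an additive constant on the torus (Lemma~\ref{lem:zero}). We write
$\bE=\E\langle\cdot\rangle$, and $\bP$ for the corresponding averaged law.

\begin{theorem}\label{thm:box}
Let $n=1$, let the potential be periodic, and fix $\beta_0>0$. There are
constants $C,c>0$, depending only on $\beta_0$, such that the following bounds
hold in $\Lambda_L$ for all $L\ge2$, $\beta\in[\beta_0,\infty]$, and $t\ge C$.
If $d=3$, then
\begin{equation}\label{eq:box3}
 \bP\Bigl\{\max_x|\phi_x|>t(\log L)^{5/2}\Bigr\}\le L^{-ct}.
\end{equation}
If $d=2$, then
\begin{equation}\label{eq:box2}
 \bP\Bigl\{\max_x|\phi_x|>tL^{1/3}\Bigr\}\le e^{-ct}.
\end{equation}
\end{theorem}
The corresponding exponents in \cite{DEHP} are $1/4$ and $1/2$. The constants
above do not depend on $R$, so no weak-disorder assumption is involved.

On the torus we obtain more precise estimates, for any number of components. Put
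$\ell_c=\max\{1,\kappa^{-1}\}$, which is the Larkin length of the
three-dimensional nearest-neighbor model.

\begin{theorem}\label{thm:torus}
Let $x,y\in\T_L$ be at distance $r\ge1$, and let $\beta\in(0,\infty]$. If $d=3$
and $\alpha=2$, then
\begin{equation}\label{eq:torus3}
 \bE|\phi_x-\phi_y|^2\le C\beta^{-1}+C\min\{\kappa r,\log^3(2+r/\ell_c)\}.
\end{equation}
If $d=3$ and $3/2<\alpha<2$, then
\begin{equation}\label{eq:toruslong}
 \bE|\phi_x-\phi_y|^2\le C\beta^{-1}+C\log(2+r).
\end{equation}
If $d=2$ and $\alpha=2$, then
\begin{equation}\label{eq:torus2}
 \bE|\phi_x-\phi_y|^2\le C\beta^{-1}\log(2+r)+Cr^{2/3}.
\end{equation}
Here $C$ depends only on $n$ and $\alpha$. In each case, if $\sigma^2$ denotes
the right-hand side, then $\bP\{|\phi_x-\phi_y|>t\sigma\}\le ne^{1-t}$ for all
$t\ge0$.
\end{theorem}
The bound \eqref{eq:torus3} shows the predicted crossover from Larkin's linear
growth to slow growth at the scale $\ell_c$. It falls short of the full
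prediction, which has the first power of the logarithm in place of the third. We
reach that power only for $\alpha<2$. We do not prove lower bounds in the
periodic case.

The structural result behind these theorems holds for every covariance $R$.

\begin{theorem}\label{thm:logconcave}
Let $\beta\in(0,\infty]$. In the box, the law of $\phi$ under $\bP$ is symmetric
and log-concave. On the torus, the same is true of $\phi$ minus its spatial
average. Moreover, for every deterministic $h$, with $\sum_xh_x=0$ in the case
of the torus,
\begin{equation}\label{eq:larkin}
 \bE(\phi,h)^2\le\beta^{-1}(h,A^{-1}h)+\kappa\|A^{-1}h\|^2.
\end{equation}
\end{theorem}
If $-\nabla^2R(0)=\kappa I$, the right-hand side of \eqref{eq:larkin} is the
exact variance in the model where each $V_x$ is replaced by its linearization at
zero. Theorem~\ref{thm:logconcave} also identifies the type of growth for
short-range potentials in the critical dimension.

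\begin{theorem}\label{thm:four}
Let $d=4$, let the potential be short-range, and fix $\beta_0>0$. There is a
constant $C$, depending only on $n$, $R$, and $\beta_0$, such that in
$\Lambda_L$, for all $L\ge2$ and $\beta\in[\beta_0,\infty]$,
\begin{equation}\label{eq:fourupper}
 \max_x\bE|\phi_x|^2\le C\log L.
\end{equation}
For every $\varepsilon\in(0,1)$ and all sufficiently large $L$, uniformly in
$\beta$,
\begin{equation}\label{eq:fourlower}
 \frac1{|\Lambda_{L/2}|}\sum_{x\in\Lambda_{L/2}}
 \bP\bigl\{|\phi_x|<\varepsilon(\log L)^{1/(n+4)}\bigr\}\le C\sqrt\varepsilon.
\end{equation}
\end{theorem}
For $n=1$, typical heights therefore lie between orders $(\log L)^{1/5}$ and
$(\log L)^{1/2}$. The bounds in \cite{DEHP} are $(\log\log L)^{1/5}$ and
$\log L$, and the prediction quoted there is $(\log L)^{0.2083\ldots}$.

The letters $C$ and $c$ denote positive constants that may change between
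occurrences. In Section~\ref{sec:rounding} they depend only on $d$ and $\alpha$.
Elsewhere their dependence is that of the statement being proved. Sums over the
letter $w$ run over the dyadic integers $1,2,4,\ldots$.

\subsection{Ideas of the proof}
We work at positive temperature, with estimates that are uniform as
$\beta\to\infty$. The main object is the mean pinning force
$f=\langle A\phi\rangle$. Slow growth of $\phi$ amounts to strong cancellation
in large-scale averages of $f$.

\medskip
\emph{Step 1: Log-concavity by pinning.}
Sample $\phi$ from the Gibbs measure and view the disorder from it, setting
$U_x=V_x(\phi_x+\cdot)$. A competing configuration $\phi+\psi$ has relative
energy
\[
 \cE(\psi)+(A\phi,\psi)-\sum_x\bigl(U_x(\psi_x)-U_x(0)\bigr).
\]
For each $\psi$ this is affine in $(\phi,U)$. The Gibbs density at $\phi$ is the
reciprocal of the integral over $\psi$ of the corresponding Boltzmann factor, so
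it is log-concave in $(\phi,U)$. Since $f_x=\langle\nabla U_x(0)\rangle$, the
Brascamp--Lieb inequality bounds the covariance of $f$ by $\kappa I$. See
Section~\ref{sec:pinned}.

\medskip
\emph{Step 2: Rounding a shift of the disorder.}
Let $G(s)$ be the free energy after the potential at each site $x$ is shifted by
$s_x$. Then $G$ is stationary, $G+\cE$ is convex, and $\nabla G(0)=f$. Convexity
bounds $(f,s)$ by $\cE(s)$ and the differences $G(\pm s)-G(0)$. This comparison
also underlies \cite{DEHP}, where the differences are estimated by
concentration. We estimate them in terms of $f$ itself. For a periodic
potential, $G(s)=G(v)$ whenever $v$ equals $s$ modulo $2\pi$. Integrating
$\nabla G$ along the segment from $0$ to $v$ gives
\[
 \cN(s)\le\cE(s)+\sqrt2\,\cN(v),\qquad \cN(s)^2=\E(f,s)^2.
\]

\medskip
\emph{Step 3: A recursion over scales.}
Take $s$ to be a cone of height $a$ and radius of order $\ell$. Its rounding
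error $v$ is a bounded sawtooth function with about $a$ jumps. Thus $\cN(s)^2$
grows like $a^2$, while $\cN(v)^2$ grows only like $a$. Let $\delta(\ell)$ be
the contribution of scale $\ell$ to the mean-square displacement. For $d=3$ and
$\alpha=2$, a Fourier computation gives
\[
 \delta(\ell)\le C\Bigl[a^2+\frac1a\sum_{w\le\ell}\delta(w)\Bigr].
\]
By Step~1, the scales below $\ell_c$ contribute a bounded amount to the sum.
Choosing $a$ proportional to the number of remaining scales gives
$\delta(\ell)\le C\log^2(2\ell/\ell_c)$. All scales carry equal weight in the
sum, which is the source of our extra logarithms. For $\alpha<2$ the weights are
summable and there is no loss.

\medskip
\emph{Step 4: From variances to the whole manifold.}
Step~3 needs translation invariance and controls only second moments. By Step~1,
each height difference has exponential tails on the scale of its standard
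deviation. A union bound then controls the oscillation over the entire torus.
This uniform estimate lets us use the torus field as a barrier for the field in
the box. See Section~\ref{sec:periodic}.

\medskip
\emph{Step 5: The critical dimension.}
For short-range potentials, we correlate the height with a linear function of
the disorder, as in the Schwartz--Soffer inequality \cite{SchwartzSoffer}. This
gives a polylogarithmic lower bound on the variance. A variance could be
produced by rare events, but a log-concave density is bounded by the reciprocal
of its standard deviation. Hence the lower bound holds for typical heights. See
Section~\ref{sec:four}.

\section{The pinned law and covariance estimates}\label{sec:pinned}

This section proves Theorem~\ref{thm:logconcave} and records the properties of
the shifted free energy that are used later. The facts about log-concave
measures that we need are stated in Appendix~\ref{app:logconcave}. We treat the
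box and the torus together, and assume $\beta<\infty$ until
Section~\ref{subsec:zero}.

Since $R$ is smooth, the fields $V_x$ have smooth versions. By stationarity and
Gaussian concentration, $\sup_u(|V_x(u)|+|\nabla V_x(u)|)/(1+|u|)$ has moments
of all orders. This justifies differentiating under the Gibbs integrals below.

\subsection{The shifted free energy}
For a deterministic shift $s=(s_x)$ with values in $\R^n$, define
\begin{equation}\label{eq:G}
 G(s)=\frac1\beta\log\int
 \exp\Bigl(-\beta\cE(\phi)+\beta\sum_xV_x(\phi_x+s_x)\Bigr)\dd\phi,
 \qquad f=\langle A\phi\rangle.
\end{equation}
The following consequences of the tilt symmetry are standard; see
\cite{SVBO,DEHP}.

\begin{lemma}\label{lem:shift}
The field $G$ is stationary, meaning that $G(s+\cdot)$ has the same law as $G$
for every $s$. The function $G+\cE$ is smooth and convex, and
\begin{equation}\label{eq:force}
 \nabla G(0)=f,\qquad f_x=\langle\nabla V_x(\phi_x)\rangle.
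\end{equation}
For every $s$,
\begin{equation}\label{eq:thermal}
 \E\bigl[\langle(A\phi,s)^2\rangle-\langle(A\phi,s)\rangle^2\bigr]
 =\beta^{-1}(s,As).
\end{equation}
\end{lemma}

\begin{proof}
The fields $V_x$ are independent and stationary, so shifting each by its own
amount preserves their joint law. This proves stationarity. Replacing $\phi$ by
$\phi-s$ in \eqref{eq:G} gives
\begin{equation}\label{eq:tilt}
 G(s)+\cE(s)=\frac1\beta\log\int e^{-\beta H(\phi)+\beta(A\phi,s)}\dd\phi,
\end{equation}
which is smooth and convex in $s$. Differentiating \eqref{eq:tilt} and
\eqref{eq:G} at $s=0$ gives the two identities in \eqref{eq:force}.

Put $F(t)=G(ts)+t^2\cE(s)$. By stationarity, the law of the nonnegative variable
$F''(t)$ does not depend on $t$, and $\E G(ts)$ is constant. Taking expectations
in
\[
 F(1)+F(-1)-2F(0)=\int_{-1}^1(1-|t|)F''(t)\dd t
\]
yields $\E F''(0)=2\cE(s)$. By \eqref{eq:tilt}, $F''(0)$ is $\beta$ times the
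Gibbs variance of $(A\phi,s)$. This proves \eqref{eq:thermal}.
\end{proof}

\subsection{The pinned joint law}
In the box, let $\cH$ be the space of configurations and put $\eta=\phi$. On the
torus, let $\cH$ be the space of configurations with spatial average zero, and
let $\eta$ be $\phi$ minus its spatial average. In the latter case, the
configuration space is parametrized by $\eta\in\cH$ and a constant in
$[0,2\pi)^n$.

Let $\cB$ be the product over the sites of copies of $C^1(\R^n)$. It is a
separable Fr\'echet space, and the law $P$ of $(V_x)$ is a Gaussian measure on
it. For $\eta\in\cH$ and $U\in\cB$, define
\[
 \Phi(\eta,U)=\log\int\exp\Bigl(-\beta\cE(\psi)-\beta(A\eta,\psi)
              +\beta\sum_xU_x(\psi_x)\Bigr)\dd\psi\in(-\infty,\infty],
\]
where $\psi$ ranges over the configuration space.

\begin{proposition}\label{prop:pinned}
Let $U_x=V_x(\phi_x+\cdot)$. Under $\bP$, the law of $(\eta,U)$ is proportional
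to
\begin{equation}\label{eq:pinned}
 J(\eta,U)\dd\eta\,P(\mathrm dU),\qquad
 J(\eta,U)=\exp\Bigl(\beta\sum_xU_x(0)-\Phi(\eta,U)\Bigr).
\end{equation}
The function $J$ is log-concave on $\cH\times\cB$, and the law of $\eta$ is
log-concave.
\end{proposition}

\begin{proof}
Let $Z$ be the partition function. Fix $\phi$, and use $\phi+\psi$ as the
integration variable in $Z$. Since
$\cE(\phi+\psi)=\cE(\phi)+(A\eta,\psi)+\cE(\psi)$, we get
\[
 Z=e^{-\beta\cE(\phi)+\Phi(\eta,U)}.
\]
The elastic energy of $\phi$ therefore cancels from the Gibbs density, and
\[
 Z^{-1}e^{-\beta H(\phi)}=J(\eta,U).
\]
For each fixed $\phi$, the map $V\mapsto U$ preserves $P$. By Fubini's theorem,
the law of $(\phi,U)$ is $J(\eta,U)\dd\phi\,P(\mathrm dU)$. On the torus,
integrating out the constant mode contributes a constant factor. This proves
\eqref{eq:pinned}.

For each $\psi$, the exponent in the definition of $\Phi$ is a continuous affine
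function of $(\eta,U)$. Thus $\Phi$ is convex by H\"older's inequality and lower
semicontinuous by Fatou's lemma. Hence $J$ is Borel and log-concave. The last
assertion follows from Lemma~\ref{lem:prekopa}.
\end{proof}

The reflection $V_x\mapsto V_x(-\,\cdot)$ preserves $P$, since $R$ is even. It
sends $\phi$ to $-\phi$. Consequently $\eta$, and also the family
$(\nabla U_x(0))_x$, has a symmetric law under $\bP$.

\subsection{The covariance of the force}
We now use the Gaussian factor in \eqref{eq:pinned}.

\begin{proposition}\label{prop:force}
For every deterministic $u$,
\begin{equation}\label{eq:forcebound}
 \E(f,u)^2\le\kappa\|u\|^2.
\end{equation}
\end{proposition}

\begin{proof}
Consider the continuous linear functional $\xi(U)=\sum_xu_x\cdot\nabla U_x(0)$.
By \eqref{eq:force}, $(f,u)=\langle\xi(U)\rangle$, so $\E(f,u)^2\le\bE\xi^2$.
Under $P$, the variable $\xi$ is centered Gaussian with variance
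\[
 \sigma^2=-\sum_xu_x\cdot\nabla^2R(0)u_x\le\kappa\|u\|^2.
\]
If $\sigma=0$ there is nothing to prove. Otherwise, Gaussian regression gives
$U=U'+\xi b$ under $P$, where $b\in\cB$ is deterministic and $U'$ is Gaussian
and independent of $\xi$. Let $P'$ be the law of $U'$. By \eqref{eq:pinned}, the
density of $\xi$ under $\bP$ is proportional to
\[
 e^{-t^2/(2\sigma^2)}\int_{\cH}\int_{\cB}J(\eta,U'+tb)\,P'(\mathrm dU')\dd\eta.
\]
The inner integral is log-concave in $(\eta,t)$ by Lemma~\ref{lem:prekopa}. The
double integral is then log-concave in $t$ by \ref{fact:prekopa}. By the
Brascamp--Lieb inequality \ref{fact:bl}, the variance of $\xi$ under $\bP$ is at
most $\sigma^2$. Its mean is zero by symmetry.
\end{proof}

\subsection{Zero temperature}\label{subsec:zero}
\begin{lemma}\label{lem:zero}
Almost surely, all minimizers of $H$ have the same value of $\eta$. As
$\beta\to\infty$, the law of $\eta$ under $\bP$ converges weakly to the law of
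this value.
\end{lemma}

\begin{proof}
The function $H$ is continuous and has compact sublevel sets. Define $G_\infty$
by
\[
 G_\infty(s)+\cE(s)=\max_\phi\{-H(\phi)+(A\phi,s)\}.
\]
The right-hand side is convex in $s$, so it is differentiable at almost every
$s$. The change of variables leading to \eqref{eq:tilt} shows that $G_\infty$ is
stationary. By Fubini's theorem, it is almost surely differentiable at $0$. For
every minimizer $\phi$ of $H$, the vector $A\phi$ is a subgradient of
$G_\infty+\cE$ at $0$. Thus $A\phi$, and with it $\eta$, is uniquely determined.
The Gibbs measures concentrate on the set of minimizers as $\beta\to\infty$,
which gives the convergence.
\end{proof}

All our conclusions pass to this weak limit. Upper bounds on second moments and
on probabilities of open sets do so by lower semicontinuity, and log-concavity
does so by \ref{fact:closure}. We therefore assume $\beta<\infty$ from now on.

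\begin{proof}[Proof of Theorem~\ref{thm:logconcave}]
Log-concavity and symmetry were proved above. Put $s=A^{-1}h$, so that
$(\phi,h)=(A\phi,s)$. Splitting the second moment into the Gibbs variance and
the squared Gibbs mean, and using \eqref{eq:thermal}, gives
\begin{equation}\label{eq:split}
 \bE(\phi,h)^2=\beta^{-1}(h,A^{-1}h)+\E(f,A^{-1}h)^2.
\end{equation}
Now \eqref{eq:larkin} follows from \eqref{eq:forcebound}.
\end{proof}

\section{Rounding estimates for the force spectrum}\label{sec:rounding}

We now work on the torus with a periodic potential. The goal is
Proposition~\ref{prop:recursion}, which bounds the force spectrum at one scale
by the spectrum at smaller scales.

Fix one of the $n$ coordinate directions. In this section all shifts point in
that direction and are identified with real functions on $\T_L$, and $f$ denotes
the corresponding component of the force. Put
\[
 \cN(s)=\bigl(\E(f,s)^2\bigr)^{1/2}.
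\]

\subsection{The rounding inequality}
\begin{lemma}\label{lem:rounding}
If $s,v:\T_L\to\R$ satisfy $s_x-v_x\in2\pi\Z$ for every $x$, then
\begin{equation}\label{eq:rounding}
 \cN(s)\le\cE(s)+\sqrt2\,\cN(v).
\end{equation}
\end{lemma}

\begin{proof}
Convexity of $G+\cE$ and \eqref{eq:force} give
\[
 \pm(f,s)\le\cE(s)+G(\pm s)-G(0).
\]
Each $V_x$ is periodic, so \eqref{eq:G} shows that $G(\pm s)=G(\pm v)$.
Therefore
\begin{equation}\label{eq:pointwise}
 |(f,s)|\le\cE(s)+\bigl(|G(v)-G(0)|^2+|G(-v)-G(0)|^2\bigr)^{1/2}.
\end{equation}
Next write
\[
 G(\pm v)-G(0)=\pm\int_0^1(\nabla G(\pm tv),v)\dd t.
\]
By stationarity, $\nabla G(\pm tv)$ has the same law as $f$ for every $t$.
Jensen's inequality thus gives $\E|G(\pm v)-G(0)|^2\le\cN(v)^2$. Taking $L^2$
norms in \eqref{eq:pointwise} completes the proof.
\end{proof}

\subsection{A test function and its rounding error}
For $k\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$, write
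$\widehat s(k)=\sum_xs_xe^{-ik\cdot x}$. The law of $f$ is translation
invariant, so its distinct Fourier coefficients are orthogonal in $L^2$. Hence
\begin{equation}\label{eq:spectral}
 \cN(s)^2=\sum_km(k)|\widehat s(k)|^2,\qquad m(k)=L^{-2d}\E|\widehat f(k)|^2.
\end{equation}
We have $m(0)=0$, because $A$ annihilates constants. For dyadic $w$, define
\begin{equation}\label{eq:delta}
 \delta(w)=w^{2\alpha}\sum_{|k|_\infty\le\pi/w}m(k).
\end{equation}
Then $\delta(w)=0$ for $w>L/2$. Proposition~\ref{prop:force} gives
$m(k)\le\kappa L^{-d}$, and there are at most $C(L/w)^d$ nonzero frequencies in
\eqref{eq:delta}. Thus
\begin{equation}\label{eq:apriori}
 \delta(w)\le C\kappa w^{2\alpha-d}.
\end{equation}

The quantities $\delta(w)$ describe $m$ only through its averages over dyadic
regions. We therefore need a test function whose rounding error does not
concentrate on special frequencies. We use a radial function with a random
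radius and a random center.

\begin{lemma}\label{lem:test}
Let $a\ge1$ and $1\le\ell\le L$. There is a random pair of functions
$s,v:\T_L\to\R$, with $s-v$ taking values in $2\pi\Z$, such that
\begin{align}
 \cE(s)&\le Ca^2\ell^{d-\alpha},\label{eq:test-energy}\\
 \mathsf E|\widehat s(k)|^2&\ge ca^2\ell^{2d}
     &&\text{for }|k|_\infty\le\pi/\ell,\label{eq:test-low}\\
 \mathsf E|\widehat v(k)|^2&\le Ca\,\ell^{2d}(1+\ell|k|)^{-d-1}
     &&\text{for all }k.\label{eq:test-high}
\end{align}
Here $\mathsf E$ is expectation over the pair.
\end{lemma}

\begin{proof}
On $\R^d$, define the radial functions
\[
 S(y)=a(1-|y|)_+,\qquad
 W(y)=S(y)-2\pi\Bigl\lfloor\frac{S(y)}{2\pi}\Bigr\rfloor.
\]
Both vanish outside the unit ball. Put $b=1/(6\sqrt d)$. Let $\rho$ be uniform
on $[b\ell,2b\ell]$, and let $z$ be independent and uniform on $[0,1)^d$. Define
$s$ and $v$ by periodizing the functions $S((x-z)/\rho)$ and $W((x-z)/\rho)$ of
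$x\in\Z^d$. Since $\rho<L/2$, the periodic copies have disjoint supports.

\medskip
\emph{Step 1: The elastic energy.}
The function $s$ is supported on at most $C\ell^d$ sites, is bounded by $a$, and
changes by at most $Ca/\ell$ along an edge. H\"older's inequality in Fourier
space gives
\[
 (s,As)\le\|s\|^{2-\alpha}(s,-\Delta s)^{\alpha/2}\le Ca^2\ell^{d-\alpha}.
\]

\medskip
\emph{Step 2: Averaging over the center.}
For a bounded Borel function $Q$ on $\R^d$ with compact support, write
$\widehat Q(\xi)=\int Q(y)e^{-i\xi\cdot y}\dd y$. The function
\[
 z\longmapsto\sum_{x\in\Z^d}Q(x-z)e^{-ik\cdot(x-z)}
\]
is $\Z^d$-periodic, and its Fourier coefficients are $\widehat Q(k+p)$ for
$p\in2\pi\Z^d$. Parseval's identity therefore gives
\begin{equation}\label{eq:alias}
 \mathsf E|\widehat v(k)|^2
 =\sum_{p\in2\pi\Z^d}\mathsf E\bigl[\rho^{2d}|\widehat W(\rho(k+p))|^2\bigr].
\end{equation}
The same identity holds with $s$ and $S$ in place of $v$ and $W$. If
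$|k|_\infty\le\pi/\ell$, then $\rho|k|\le\pi/3$, so
$\widehat S(\rho k)\ge\frac12\int S\ge ca$. Keeping the term $p=0$ proves
\eqref{eq:test-low}.

\medskip
\emph{Step 3: The spectrum of the sawtooth.}
The function $\lfloor S/(2\pi)\rfloor$ is a sum of at most $a$ indicator
functions of balls of radius at most one. Hence
$\|W(\cdot+y)-W\|_{L^1}\le Ca|y|$. Since $0\le W\le2\pi$, it follows that
\[
 \int|e^{i\xi\cdot y}-1|^2|\widehat W(\xi)|^2\dd\xi
 =(2\pi)^d\|W(\cdot+y)-W\|_{L^2}^2\le Ca|y|.
\]
Average this inequality over $|y|\le1/t$. The average of $|e^{i\xi\cdot y}-1|^2$
is at least $c$ when $|\xi|\ge t$, so
\begin{equation}\label{eq:tail}
 \int_{|\xi|\ge t}|\widehat W(\xi)|^2\dd\xi\le\frac{Ca}t\qquad(t>0).
\end{equation}
Because $\widehat W$ is radial, averaging over $\rho$ is comparable to averaging
over a spherical shell. For $q\in\R^d\setminus\{0\}$, we obtain
\[
 \mathsf E|\widehat W(\rho q)|^2
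 \le\frac C{(\ell|q|)^d}\int_{b\ell|q|\le|\xi|\le2b\ell|q|}|\widehat W(\xi)|^2\dd\xi
 \le\frac{Ca}{(\ell|q|)^{d+1}}.
\]
Together with $|\widehat W|\le C$, this bounds the term $p=0$ in
\eqref{eq:alias} by the right-hand side of \eqref{eq:test-high}. For $p\ne0$ we
have $|k+p|\ge c|p|$, so the other terms sum to at most
$Ca\ell^{2d}\ell^{-d-1}$. Since $1+\ell|k|\le C\ell$, this proves
\eqref{eq:test-high}.
\end{proof}

\subsection{The recursion}
\begin{proposition}\label{prop:recursion}
There is a constant $C_1\ge1$, depending only on $d$ and $\alpha$, such that for
every dyadic $\ell$ and every $a\ge1$,
\begin{equation}\label{eq:recursion}
 \delta(\ell)\le C_1\biggl[a^2+\frac1a\sum_{w\le\ell}
 \Bigl(\frac w\ell\Bigr)^{d+1-2\alpha}\delta(w)\biggr].
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\ell\le L$, since otherwise $\delta(\ell)=0$. Apply
Lemma~\ref{lem:rounding} to each realization of the pair from
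Lemma~\ref{lem:test}. Square the inequality and average over the pair. By
\eqref{eq:spectral} and \eqref{eq:test-energy}--\eqref{eq:test-high},
\[
 ca^2\ell^{2d-2\alpha}\delta(\ell)
 \le Ca^4\ell^{2d-2\alpha}+Ca\ell^{2d}\sum_km(k)(1+\ell|k|)^{-d-1}.
\]
Split the last sum into the region $|k|_\infty\le\pi/\ell$ and the shells
$\pi/(2w)<|k|_\infty\le\pi/w$ with $w<\ell$. This bounds it by
\[
 C\sum_{w\le\ell}(w/\ell)^{d+1}w^{-2\alpha}\delta(w).
\]
Dividing by $a^2\ell^{2d-2\alpha}$ gives \eqref{eq:recursion}.
\end{proof}

\section{Fluctuations in a periodic potential}\label{sec:periodic}

We first solve the recursion and deduce the estimates on the torus. We then use
their exponential tails to compare the torus with the box.

\subsection{Estimates on the torus}
\begin{proposition}\label{prop:delta}
For every dyadic $\ell$,
\[
 \delta(\ell)\le
 \begin{cases}
 C\log^2(2\ell/\ell_c),&d=3,\ \alpha=2,\ \ell\ge\ell_c,\\
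 C,&d=3,\ \alpha<2,\\
 C\ell^{2/3},&d=2,\ \alpha=2.
 \end{cases}
\]
If $d=3$ and $\alpha=2$, then also $\sum_{w<\ell_c}\delta(w)\le C$. The
constants depend only on $\alpha$.
\end{proposition}

\begin{proof}
Each $\delta(w)$ is finite by \eqref{eq:apriori}, and only finitely many are
nonzero. The maxima below are therefore finite and attained.

Suppose $d=3$ and $\alpha=2$. If $\kappa\ge1$, the sum over $w<\ell_c$ is empty.
Otherwise \eqref{eq:apriori} bounds it by $C\kappa\ell_c=C$. Now let
$\ell\ge\ell_c$, and put
\[
 N=\log_2(2\ell/\ell_c),\qquad K=\max_{\ell_c\le w\le\ell}\delta(w).
\]
There are at most $N$ dyadic integers in this range. Apply \eqref{eq:recursion}
at a scale attaining $K$, with $a=2C_1N$. We obtain
\[
 K\le C_1\Bigl[a^2+\frac{C+NK}a\Bigr]\le CN^2+\frac K2,
\]
and hence $K\le CN^2$.

Suppose $d=3$ and $\alpha<2$. The weights in \eqref{eq:recursion} sum to at most
$B=(1-2^{2\alpha-4})^{-1}$. Put $K=\max_w\delta(w)$, and apply
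\eqref{eq:recursion} at a maximizing scale with $a=2C_1B$. This gives
$K\le C_1a^2+K/2$.

Finally, suppose $d=2$ and $\alpha=2$. Put $K=\max_ww^{-2/3}\delta(w)$, and let
$\ell$ attain the maximum. Since $\sum_ww^{-1/3}<5$, \eqref{eq:recursion} gives
\[
 K\ell^{2/3}\le C_1\bigl[a^2+5K\ell/a\bigr].
\]
The choice $a=10C_1\ell^{1/3}$ yields $K\le100C_1^3+K/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
It suffices to treat one component. Apply \eqref{eq:split} with $h=\1_x-\1_y$.
On the shell $\pi/(2w)<|k|_\infty\le\pi/w$, the symbol of $A$ is at least
$cw^{-\alpha}$, and $|\widehat h(k)|^2\le C\min\{1,r^2/w^2\}$. The shell
contains at most $C(L/w)^d$ frequencies. By \eqref{eq:spectral} and
\eqref{eq:delta},
\begin{equation}\label{eq:scales}
 \bE(\phi,h)^2\le C\sum_w\min\Bigl\{1,\frac{r^2}{w^2}\Bigr\}
 \bigl(\beta^{-1}w^{\alpha-d}+\delta(w)\bigr).
\end{equation}
The terms containing $\beta^{-1}$ sum to at most $C\beta^{-1}$ when $d=3$, and
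to at most $C\beta^{-1}\log(2+r)$ when $d=\alpha=2$.

For $d=3$ and $\alpha=2$, inserting \eqref{eq:apriori} bounds the remaining sum
by $C\kappa r$. Inserting Proposition~\ref{prop:delta} instead bounds it by
\[
 C+C\sum_{w\ge\ell_c}\min\Bigl\{1,\frac{r^2}{w^2}\Bigr\}\log^2(2w/\ell_c)
 \le C\log^3(2+r/\ell_c).
\]
This proves \eqref{eq:torus3}. The other two cases of
Proposition~\ref{prop:delta} give \eqref{eq:toruslong} and \eqref{eq:torus2} in
the same way.

By Theorem~\ref{thm:logconcave} and \ref{fact:closure}, each component of
$\phi_x-\phi_y$ is centered and log-concave. If $|\phi_x-\phi_y|>t\sigma$, then
some component exceeds $t$ times its own standard deviation in absolute value.
The tail bound follows from \ref{fact:tails}.
\end{proof}

\begin{remark}
Apart from the dependence on $\kappa$, the second-moment bounds use only that
the potentials are independent, identically distributed, stationary, and
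periodic, with $\E\|V_x\|_{C^1}^2<\infty$. With $\ell_c=1$, and without the term
$\kappa r$, they therefore hold for the random-phase sine-Gordon model with
fixed amplitude and uniform phases. The Larkin crossover, the tail bounds, and
the proof of Theorem~\ref{thm:box} rely on the Gaussian pinned law.
\end{remark}

\subsection{Zero boundary values}
Let $n=1$ and $\alpha=2$. For a configuration on the torus, write
$\osc\phi=\max_{x,y}(\phi_x-\phi_y)$. We use the following theorem of Preston
\cite{Preston}. If $p$ and $p'$ are positive probability densities on $\R^N$
with
\[
 p'(\phi\vee\phi')\,p(\phi\wedge\phi')\ge p'(\phi')\,p(\phi)
 \quad\text{for all }\phi,\phi',
\]
then $p'$ stochastically dominates $p$.

\begin{lemma}\label{lem:barrier}
Let $\phi$ be the field in $\Lambda_L$, and let $\phi'$ be the field on
$\T_{2L+3}$. For every $u\ge0$,
\[
 \bP\Bigl\{\max_x|\phi_x|>u+2\pi\Bigr\}\le2\,\bP\{\osc\phi'>u\}.
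\]
\end{lemma}

\begin{proof}
Identify the torus with $\Lambda_{L+1}$, and use the same disorder on
$\Lambda_L$ in both models. Fix the disorder, and choose the representative of
$\phi'$ whose value at one fixed site out of $\Lambda_L$ lies in $[0,2\pi)$.
Condition on the values $\tau$ of $\phi'$ outside $\Lambda_L$, and let $j$ be
the largest integer with $2\pi j\le\min\tau$. By periodicity, the restriction of
$\phi'-2\pi j$ to $\Lambda_L$ has the Gibbs law with boundary values
$\tau-2\pi j\ge0$.

For real numbers $a,b,a',b'$,
\[
 (a\vee a'-b\vee b')^2+(a\wedge a'-b\wedge b')^2\le(a-b)^2+(a'-b')^2.
\]
The single-site terms in $H$ satisfy the corresponding relation with equality.
Preston's theorem thus shows that the Gibbs law with boundary values
$\tau-2\pi j$ dominates the one with zero boundary values. Since
$\max(\phi'-2\pi j)\le\osc\phi'+2\pi$, averaging over $\tau$ and the disorder
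gives
\[
 \bP\Bigl\{\max_x\phi_x>u+2\pi\Bigr\}\le\bP\{\osc\phi'>u\}.
\]
The symmetry of $\phi$ gives the same bound for $-\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Put $M=2L+3$, and let $\phi'$ be the field on $\T_M$.

Suppose $d=3$. By Theorem~\ref{thm:torus} and $\ell_c\ge1$, every difference
$\phi'_x-\phi'_y$ has standard deviation at most $C(\log L)^{3/2}$, with
exponential tails on that scale. A union bound over pairs of sites gives
\[
 \bP\{\osc\phi'>u\}\le M^6\exp\bigl(1-cu(\log L)^{-3/2}\bigr).
\]
Take $u=t(\log L)^{5/2}-2\pi$. For $t\ge C$, Lemma~\ref{lem:barrier} yields
\eqref{eq:box3}.

Suppose $d=2$. Label the sites by $\{0,\ldots,M-1\}^2$. Put
$N=\lceil\log_2M\rceil$ and $\pi_j(x)=2^j\lfloor x/2^j\rfloor$, coordinatewise.
Then $\pi_0(x)=x$ and $\pi_N(x)=0$. For $0\le j<N$, there are at most $4^{N-j}$
distinct increments $\phi'_{\pi_j(x)}-\phi'_{\pi_{j+1}(x)}$. By
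\eqref{eq:torus2}, each has standard deviation at most $C2^{j/3}$. Outside an
event of probability at most
\[
 \sum_{j<N}4^{N-j}e^{1-u-2(N-j)}\le Ce^{-u},
\]
all increments at each level $j$ are bounded by $C2^{j/3}(u+2(N-j))$. Summing
over $j$ gives $\osc\phi'\le C(1+u)L^{1/3}$ outside this event. Now
\eqref{eq:box2} follows from Lemma~\ref{lem:barrier}.
\end{proof}

\section{Fluctuations in the critical dimension}\label{sec:four}

Let $d=4$, work in $\Lambda_L$, and assume that the potential is short-range. We
first prove an exact identity for the correlation between a height and the
disorder. We use it to show that few sites have small variance, and then apply
log-concavity.

Write $\Gamma(x,y)$ for the kernel of $(-\Delta)^{-1}$ in $\Lambda_L$. The Green
function of $\Z^4$ is comparable to $(1+|x-y|)^{-2}$. It differs from
$\Gamma(x,y)$ by an average of its values between $y$ and the sites just outside
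the box \cite[Chapter~4]{LawlerLimic}. Hence
\begin{equation}\label{eq:green-upper}
 0\le\Gamma(x,y)\le C(1+|x-y|)^{-2}
\end{equation}
for all $x,y$, and, for large $L$,
\begin{equation}\label{eq:green-lower}
 \Gamma(x,y)\ge c(1+|x-y|)^{-2}
 \qquad\text{if }x,y\in\Lambda_{L/2},\ |x-y|_\infty\le\sqrt L.
\end{equation}

\subsection{Correlation with the disorder}
Let $\phi_x^1$ denote the first component of $\phi_x$, and let $e_1$ be the
first coordinate vector in $\R^n$.

\begin{lemma}\label{lem:response}
Let $\omega\in C_c^\infty(\R^n)$, and put $g=R*\omega$ and
$Y_y=\int V_y(u)\omega(u)\dd u$. For $x,y\in\Lambda_L$,
\begin{equation}\label{eq:response}
 \E\bigl[\langle\phi_x^1\rangle Y_y\bigr]=\Gamma(x,y)\,\bE\,\partial_1g(\phi_y).
\end{equation}
\end{lemma}

\begin{proof}
Since $\E[Y_yV_y(u)]=g(u)$, Gaussian integration by parts shows that the
left-hand side equals $\beta\,\E\Cov(\phi^1_x,g(\phi_y))$. Here the covariance
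is taken under the Gibbs measure.

Let $\langle\cdot\rangle_t$ be the Gibbs expectation for the Hamiltonian
$H-t\phi_x^1$, and put $s_y=t\Gamma(x,y)e_1$. Then $t\phi_x^1=(A\phi,s)$. By the
change of variables in \eqref{eq:tilt}, this Gibbs measure is the translate by
$s$ of the Gibbs measure for the shifted potentials $V_y(s_y+\cdot)$. These have
the original law, so
\[
 \E\langle g(\phi_y)\rangle_t=\bE\,g\bigl(\phi_y+t\Gamma(x,y)e_1\bigr).
\]
The same translation shows that the expected derivative of
$\langle g(\phi_y)\rangle_t$ in $t$ is
\[
 \beta\,\E\Cov\bigl(\phi_x^1,g(\phi_y+t\Gamma(x,y)e_1)\bigr).
\]
This is continuous in $t$, and the corresponding expectation with absolute
values is bounded. By Fubini's theorem we may differentiate the preceding
identity at $t=0$, which gives \eqref{eq:response}.
\end{proof}

\begin{proposition}\label{prop:few}
For $h\ge1$, let $B=\{x\in\Lambda_{L/2}:\bE|\phi_x|^2\le h^2\}$. For all
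sufficiently large $L$,
\begin{equation}\label{eq:few}
 |B|\le\frac{Ch^{n+4}L^4}{\log L}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: A lower bound at each site of $B$.}
Fix $\vartheta\in C_c^\infty(\R^n)$ equal to one on the unit ball. In
Lemma~\ref{lem:response}, take $\omega(u)=u_1\vartheta(u/(Kh))$, where $K$ is a
large constant. Then $|\partial_1g|\le C$, uniformly in $K$ and $h$. If $R$ is
supported in the ball of radius $K/2$, then $\partial_1g(u)=\int R$ for
$|u|\le Kh/2$. For $y\in B$, Chebyshev's inequality gives
$\bP\{|\phi_y|>Kh/2\}\le4/K^2$. We can therefore fix $K$, depending only on $n$
and $R$, so that
\[
 \bE\,\partial_1g(\phi_y)\ge\frac12\int R\quad(y\in B),\qquad
 \E Y_y^2\le\|R\|_{L^1}\|\omega\|_{L^2}^2\le Ch^{n+2}.
\]
For $x\in B$, put $Y=\sum_{y\in B}\Gamma(x,y)Y_y$ and
$\Sigma_x=\sum_{y\in B}\Gamma(x,y)^2$. The variables $Y_y$ are independent and
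centered, so $\E Y^2\le Ch^{n+2}\Sigma_x$. By \eqref{eq:response},
$\E[\langle\phi_x^1\rangle Y]\ge c\Sigma_x$. The Cauchy--Schwarz inequality now
gives
\begin{equation}\label{eq:site}
 h^2\ge\E\langle\phi_x^1\rangle^2\ge ch^{-n-2}\Sigma_x.
\end{equation}

\medskip
\emph{Step 2: Summing over scales.}
For each dyadic $w\le\sqrt L$, cover $\Lambda_{L/2}$ by at most $C(L/w)^4$
disjoint cubes $Q$ of side $w$. For fixed $x$ and $y$, the sum of $w^{-4}$ over
the scales at which they share a cube is at most $C(1+|x-y|)^{-4}$. By
\eqref{eq:green-lower} and Cauchy--Schwarz,
\[
 \sum_{x\in B}\Sigma_x\ge c\sum_{w\le\sqrt L}w^{-4}\sum_Q|B\cap Q|^2
 \ge\frac{c|B|^2\log L}{L^4}.
\]
By \eqref{eq:site}, the left-hand side is at most $Ch^{n+4}|B|$. This proves
\eqref{eq:few}.
\end{proof}

\subsection{Typical heights}
\begin{proof}[Proof of Theorem~\ref{thm:four}]
By \eqref{eq:larkin} and \eqref{eq:green-upper},
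\[
 \bE|\phi_x|^2\le n\beta^{-1}\Gamma(x,x)+n\kappa\sum_y\Gamma(x,y)^2\le C\log L.
\]
This is \eqref{eq:fourupper}.

For the lower bound, apply Proposition~\ref{prop:few} with
$h=\sqrt\varepsilon\,(\log L)^{1/(n+4)}$, which is at least one for large $L$.
The set $B$ occupies a fraction at most $C\varepsilon^{(n+4)/2}$ of
$\Lambda_{L/2}$. If $x\in\Lambda_{L/2}\setminus B$, then some component of
$\phi_x$ has variance greater than $h^2/n$. This component is centered and
log-concave by Theorem~\ref{thm:logconcave}. By \ref{fact:tails}, its density is
at most $\sqrt n/h$. Hence
\[
 \bP\{|\phi_x|<\sqrt\varepsilon\,h\}\le2\sqrt{n\varepsilon}.
\]
Adding the contributions of $B$ and its complement proves \eqref{eq:fourlower}.
\end{proof}

\appendix
\section{Log-concave measures}\label{app:logconcave}

A nonnegative function $J$ on a vector space is log-concave if
\[
 J((1-\theta)x+\theta y)\ge J(x)^{1-\theta}J(y)^\theta\qquad(0<\theta<1).
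\]
A Borel probability measure $\mu$ is log-concave if
\[
 \mu_*((1-\theta)K+\theta K')\ge\mu(K)^{1-\theta}\mu(K')^\theta
\]
for all Borel sets $K,K'$ and all $0<\theta<1$, where $\mu_*$ is the inner
measure. We use the following published results.

\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item\label{fact:prekopa}
Integrating a log-concave function on $\R^N$ over some of its variables gives a
log-concave function of the others. A probability measure with a log-concave
density is log-concave \cite{Prekopa}.
\item\label{fact:closure}
Linear images and weak limits of log-concave probability measures on $\R^N$ are
log-concave. A probability measure on a separable Fr\'echet space is log-concave
if all its finite-dimensional continuous linear images are log-concave
\cite{Borell}.
\item\label{fact:bl}
A probability density on $\R$ of the form $e^{-t^2/(2\sigma^2)}J(t)$, with $J$
log-concave, has variance at most $\sigma^2$
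\cite[Theorem~5.1]{BrascampLieb}.
\item\label{fact:tails}
If a real random variable $X$ is centered and log-concave, with variance
$\sigma^2>0$, then its density is at most $1/\sigma$, and the probability that
$|X|>t\sigma$ is at most $e^{1-t}$ \cite[Lemmas~5.5 and~5.7]{LovaszVempala}.
\end{enumerate}

We also need the following standard consequence of \ref{fact:closure}, which
allows us to integrate out the infinite-dimensional disorder.

\begin{lemma}\label{lem:prekopa}
Let $P$ be a Gaussian measure on a separable Fr\'echet space $\cB$, and let
$J:\R^N\times\cB\to[0,\infty)$ be Borel and log-concave. Then
$t\mapsto\int J(t,U)\,P(\mathrm dU)$ is log-concave.
\end{lemma}

\begin{proof}
For $b\in\R$, let $\mu_b$ be the product of $P$ and the probability measure
$e^{r-b}\1_{\{r<b\}}\dd r$ on $\R$. Each finite-dimensional image of $\mu_b$ is
a linear image of the product of a finite-dimensional Gaussian law and this
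exponential law. Hence $\mu_b$ is log-concave by \ref{fact:prekopa} and
\ref{fact:closure}. The sets $K_t=\{(U,r):e^r<J(t,U)\}$ satisfy
\[
 (1-\theta)K_t+\theta K_{t'}\subset K_{(1-\theta)t+\theta t'},\qquad
 \mu_b(K_t)=e^{-b}\int\min\{J(t,U),e^b\}\,P(\mathrm dU).
\]
Thus the last integral is log-concave in $t$. Letting $b\to\infty$ and using
monotone convergence proves the lemma.
\end{proof}

In our applications, the integral in Lemma~\ref{lem:prekopa} is finite almost
everywhere and positive on a set of positive measure. Log-concavity then forces
it to be finite everywhere.

\end{document}
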